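\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Y}{{\rm Y}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ve}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Op}{{\rm Op}}
\newcommand{\IC}{{\rm IC}}
\newcommand{\Ch}{{\rm CC}}
\newcommand{\tr}{{\rm tr}\,}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Spectra of Bethe subalgebras]
{Spectra of Bethe subalgebras\\[0.2em]
in irreducible representations of Yangians}
\author{Claude}
\date{Autonomous unpublished manuscript}


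\maketitle

\begin{abstract}
The Bethe subalgebras of the Yangian for $\gl_n$ are deformations
of its Gelfand--Tsetlin subalgebra. We find their spectra, with
multiplicities, in all finite-dimensional irreducible
representations and for all regular diagonal twists. The eigenvalues
are the Fuchsian differential operators whose monodromy data lie in
the characteristic variety of the intersection cohomology complex of a
Schubert variety. For a generic twist and a weight with
entries $0$ and $1$, the multiplicities of the eigenvalues are the
coefficients of the characteristic cycle.
\end{abstract}

\section{Introduction}

Bases of Gelfand--Tsetlin type for tame representations of the Yangian
$\Y(\gl_n)$ are due to Nazarov and Tarasov~\cite{nt}. Futorny, Molev and
Ovsienko~\cite{fmo} constructed such bases for the finite $W$-algebras of
type $A$, under a generality condition on the highest weight. In both cases
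the basis vectors are the eigenvectors of a commutative subalgebra, and
the eigenvalues are described by betweenness conditions. In a general
irreducible representation this subalgebra is not semisimple, and its
spectrum is accessible through the alternating character formulas of
Brundan and Kleshchev~\cite{bk}.

The Gelfand--Tsetlin subalgebra of $\Y(\gl_n)$ is a limit of the
{\it Bethe subalgebras\/} $\Bc(z)$, which depend on a twist
$z=(z_1,\dots,z_n)$; see \cite{no}. Finding their spectra is the basic
problem for the associated spin chains. Mukhin, Tarasov and
Varchenko~\cite{mtv2} solved it for tensor products of vector
representations in terms of spaces of quasi-exponentials. For the Gaudin
model, the spectrum is described by opers with trivial monodromy;
see Feigin, Frenkel and Rybnikov~\cite{ffr}.
An irreducible $\Y(\gl_n)$-module is, up to a scalar twist, a subquotient
of a tensor product of vector representations, so its eigenvalues are among
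those found in \cite{mtv2}. It remains to decide which of them occur and
how many times. We know of no earlier answer for general irreducible
modules.

The purpose of this paper is to give one. In more detail, the irreducible
modules $L_w$ are labeled by permutations $w$ together with two tuples of
exponents. An eigenvalue of $\Bc(z)$ is encoded by a differential operator
$D$ in a variable $x$, whose singularities other than $0$ and $\infty$ are
apparent. The logarithm of the unipotent part of the monodromy of $D$,
together with the two flags defined by the growth of solutions at $0$ and
$\infty$, is a point of the Steinberg variety. We prove that $D$ occurs in
$L_w$ if and only if this point belongs to the characteristic variety of
the intersection cohomology complex $\IC_w$. Moreover, if
\[
\Ch(\IC_w)=\sum_y m_{yw}\,[C_y]
\]
is the characteristic cycle, then the multiplicity of $D$ equals
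\[
\sum_y m_{yw}\,d_y(D),
\]
where $d_y(D)$ is a local degree of a Wronski map and does not depend
on $w$ (Theorem~\ref{thm:main}). No generality condition is imposed on the
module or the weight, and the $z_i$ need only be distinct and nonzero.
For generic $z$ and weights with entries $0$ and $1$, the multiplicities
are the numbers $m_{yw}$ themselves (Theorem~\ref{thm:simple}). In these
weights the simplicity of the spectrum is thus a question about
singularities of Schubert varieties. In the Gelfand--Tsetlin limit we get
a description of the patterns occurring in any irreducible module
(Corollary~\ref{cor:gt}).

We start from the generic modules of \cite{fmo} and follow the eigenvalues
as the highest weight becomes special. The passage from difference to
differential operators is the bispectral duality of \cite{mtv1}, and
Lemmas~\ref{lem:kernel} and \ref{lem:generic} are versions of results of
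that theory. The use of the Grothendieck--Springer resolution as a model
for opers with resonant exponents goes back to Frenkel and
Gaitsgory~\cite{fg}. Breuil, Hellmann and Schraen~\cite{bhs} brought
characteristic cycles into their local model of the trianguline variety by
a similar specialization argument.

Two questions are not settled here. For weights with an entry greater
than $1$ we do not show that the local degrees are generically at
most $1$, so our condition for simplicity of the spectrum is only proved
to be necessary there. Also, among the finite $W$-algebras we treat only
those of rectangular pyramids, which are quotients of $\Y(\gl_n)$.

\section{Bethe subalgebras and standard modules}

We refer to \cite{m} for the basic properties of $\Y(\gl_n)$. Its generator
matrix $T(u)=\sum e_{ij}\otimes t_{ij}(u)$ satisfies the $RTT$ relation
with $R(u)=1-Pu^{-1}$, where $P$ is the permutation operator. Set
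\[
T_{[k]}(u)=T_1(u)\,T_2(u-1)\dots T_k(u-k+1).
\]
If $A^{(k)}$ and $H^{(k)}$ are the antisymmetrizing and symmetrizing
idempotents on $(\CC^n)^{\otimes k}$, then
\begin{equation}\label{fusion}
A^{(k)}T_{[k]}=A^{(k)}T_{[k]}A^{(k)},\qquad
T_{[k]}H^{(k)}=H^{(k)}T_{[k]}H^{(k)}.
\end{equation}
For $K={\rm diag}(z_1,\dots,z_n)$ put
\[
\tau_k(u)=\tr A^{(k)}K^{\otimes k}\,T_{[k]}(u),\qquad
h_k(u)=\tr K^{\otimes k}\,T_{[k]}(u)H^{(k)},
\]
with $\tau_0=h_0=1$. The coefficients of $\tau_1(u),\dots,\tau_n(u)$
generate the commutative algebra $\Bc(z)$. The MacMahon identity for the
Manin matrix $KT(u)e^{-\partial_u}$ (see \cite{cfr, mr}) reads
\begin{equation}\label{macmahon}
\sum_{k=0}^s(-1)^k\,h_{s-k}(u)\,\tau_k(u-s+k)=0,\qquad s\geqslant 1.
\end{equation}
In particular, the coefficients of $h_k(u)$ belong to $\Bc(z)$.
If all ratios $z_{i+1}/z_i$ tend to zero, then
\begin{equation}\label{limit}
\tau_k(u)/(z_1\dots z_k)\to a_k(u),
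\end{equation}
where the principal quantum minors $a_k(u)$ are the Gelfand--Tsetlin series
of \cite{fmo}. Unless stated otherwise, the $z_i$ are distinct and nonzero.
The algebra $\Bc(z)$ preserves each $\gl_n$-weight space $V[\nu]$ of a
module $V$. The {\it multiplicity\/} of an eigenvalue of $\Bc(z)$ is the
dimension of its generalized eigenspace.

Let $S_m(b)$ be the space of homogeneous polynomials of degree $m$ in
$y_1,\dots,y_n$, with the action
\[
t_{ij}(u)\mapsto\delta_{ij}+\frac{E_{ij}}{u+b},\qquad
E_{ij}=y_i\,\frac{\partial}{\partial y_j}.
\]
It is zero for $m<0$.

Fix $\al,\be\in\CC^l$ with $\al_a-\be_a\in\ZZ$ for all $a$ and
$N=\sum_a(\al_a-\be_a)>0$. We arrange the indices in consecutive blocks,
one for each class $c\in\CC/\ZZ$ which occurs, so that within a block the
$\be_a$ weakly increase and the $\al_a$ weakly decrease. Let $W$ be the
group of permutations preserving the blocks. For $w\in W$ and
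$\ve\in\CC^l$ set $m_a=\al_{w(a)}-\be_a$ and
\[
V_w(\ve)=S_{m_1}(\be_1+\ve_1)\otimes\dots\otimes S_{m_l}(\be_l+\ve_l),
\qquad V_w=V_w(0).
\]
The weights $\nu$ of these modules satisfy $\nu_i\geqslant0$ and
$\sum\nu_i=N$, which we assume from now on. Let $P_{yw}$ denote the
Kazhdan--Lusztig polynomials of $W$.

The next statement is known. It is the image of the Kazhdan--Lusztig
character formula for $\gl_l$ under the composition of the
Arakawa--Suzuki functor \cite{as, s} and the Drinfeld functor \cite{a, d}.
Both functors are exact and take an irreducible module to an irreducible
module or zero. We normalize them so that segments correspond to symmetric
powers.

\begin{prop}\label{prop:kl}
The element
\begin{equation}\label{kl}
[L_w]=\sum_{y\leqslant w}(-1)^{\ell(w)-\ell(y)}P_{yw}(1)\,[V_y]
\end{equation}
of the Grothendieck group is zero or the class of an irreducible
subquotient $L_w$ of $V_w$. Up to an automorphism $T(u)\mapsto g(u)T(u)$,
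with a scalar series $g(u)$, every finite-dimensional irreducible
$\Y(\gl_n)$-module is of the form $L_w$ for suitable $l,\al,\be$ and $w$.
\end{prop}

Such an automorphism multiplies each $\tau_k(u)$ by a scalar series, so it
is enough to study the modules $L_w$. Write $b_a=\be_a+\ve_a$ and
\[
\si_k(u)=(u+b_1)\dots(u+b_l)\,\tau_k(u).
\]
Put also
\[
\theta=x\frac{d}{dx},\qquad q(x)=\prod_{i=1}^n(1-z_ix),\qquad
f_{z,\nu}(x)=\prod_{i=1}^n(1-z_ix)^{\nu_i}.
\]
All Wronskians will be formed with the derivation $\theta$.

\begin{lemma}\label{lem:poly}
The series $\si_k(u)$ act on $V_w(\ve)$ as polynomials in $u$ of degree at
most $l$, whose coefficients are polynomial in $z$ and $\ve$. Given an
eigenvalue of $\Bc(z)$ on $V_w(\ve)[\nu]$, replace each $\si_k$ by its
value and set
\begin{equation}\label{oper}
D=\frac{(-1)^l}{q(x)}\sum_{k=0}^n(-x)^k\,\si_k(-\theta).
\end{equation}
Then $D$ is monic of order $l$ in $\theta$, and the Wronskian of a basis of
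its solutions is proportional to $x^{b_1+\dots+b_l}f_{z,\nu}(x)$.
\end{lemma}

\begin{proof}
For the matrix $E=[E_{ij}]$ we have $A^{(k)}E_iE_j=-A^{(k)}E_j$ whenever
$i<j\leqslant k$. By induction, on $S_m(b)$,
\[
A^{(k)}T_{[k]}(u)=A^{(k)}\Big(1+\frac{E_1+\dots+E_k}{u+b}\Big).
\]
By \eqref{fusion}, the corresponding expression on $V_w(\ve)$ is the
product of $l$ such factors, which gives the first claim. Next,
\[
\sum_k(-x)^k\tau_k(u)=q(x)\Big(1-u^{-1}\sum_i\frac{\nu_iz_ix}{1-z_ix}
+O(u^{-2})\Big)
\]
on $V_w(\ve)[\nu]$. Hence the coefficient of $\theta^l$ in $D$ is $1$, and
that of $\theta^{l-1}$ is
$-\theta\log\big(x^{b_1+\dots+b_l}f_{z,\nu}\big)$.
\end{proof}

For fixed $z$ we identify an eigenvalue with its operator $D$.
Call $\ve$ {\it nonresonant\/} if $b_a-b_{a'}\notin\ZZ$ for all $a\ne a'$.

\begin{lemma}\label{lem:kernel}
If $\ve$ is nonresonant, then each eigenvalue $D$ on $V_w(\ve)$ has a basis
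of solutions $x^{b_a}p_a(x)$, $a=1,\dots,l$, where $p_a$ is a polynomial of
degree at most $m_a$.
\end{lemma}

\begin{proof}
On $S_m(b)$ the residue of $T_{[j]}(u)H^{(j)}$ at the simple pole
$u=-b$ is
\begin{equation}\label{res}
E_1\,(1-E_2)\Big(1-\frac{E_3}{2}\Big)\dots
\Big(1-\frac{E_j}{j-1}\Big)H^{(j)}.
\end{equation}
Use colons for the normal ordering which puts derivatives to the right.
Then
\[
{:}E_1\dots E_r{:}\;E_{r+1}={:}E_1\dots E_{r+1}{:}
+\sum_{i=1}^r{:}E_1\dots E_r{:}\;P_{i,r+1}.
\]
The transposition $P_{i,r+1}$ commutes with the later factors of
\eqref{res} and is absorbed by $H^{(j)}$. Therefore \eqref{res} is
proportional to ${:}E_1\dots E_j{:}\,H^{(j)}$, which vanishes on $S_m(b)$
for $j>m$. By \eqref{fusion} and nonresonance, $h_j(u)$ has at most a
simple pole at $u=-b_a$ on $V_w(\ve)$, and is regular there for $j>m_a$.

Define scalars $c_j$ from our eigenvalue by
\[
c_0=\frac{1}{\si_0'(-b_a)},\qquad
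c_j=\frac{{\rm res}_{u=-b_a}\,h_j(u)}{\si_0(-b_a-j)}\quad
\text{for } j\geqslant1.
\]
The residue of \eqref{macmahon} at $u=-b_a$ gives
\[
\sum_{k=0}^s(-1)^k\,c_{s-k}\,\si_k(-b_a-s+k)=0,
\]
and this also holds for $s=0$. These relations say that $D$ annihilates
$\sum_jc_j\,x^{b_a+j}$. Finally, $c_0\ne0$ and $c_j=0$ for $j>m_a$.
\end{proof}

An $l$-dimensional space of functions holomorphic near a point is called
{\it nondegenerate\/} there if the space of their jets of order $l-2$ has
dimension $l-1$. This holds whenever the Wronskian has at most a simple
zero. We will also use the following fact.

\smallskip
\noindent$(*)$\quad
{\it If the coefficients of a monic operator of order $l$ have at most
simple poles at a point of $\CC^*$, and all its solutions are holomorphic
there, then the space of solutions is nondegenerate at this point.}

\smallskip
\noindent
Indeed, the $l$ distinct vanishing orders of solutions exhaust the roots of
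the indicial polynomial, and these roots include $0,1,\dots,l-2$.

Suppose that all $m_a\geqslant0$ and that $\ve$ is nonresonant. Let
$\Omega=\PP^{m_1}\times\dots\times\PP^{m_l}$ parameterize the tuples
$(p_1,\dots,p_l)$ of nonzero polynomials with $\deg p_a\leqslant m_a$, each
taken up to a scalar. The functions $x^{b_a}p_a$ are linearly independent,
so their Wronskian, divided by $x^{b_1+\dots+b_l}$, is a nonzero polynomial
of degree at most $N$. The resulting morphism $\Omega\to\PP^N$ is defined
by sections of the ample bundle $\mathcal O(1,\dots,1)$. Hence it is
finite.

\begin{lemma}\label{lem:generic}
Let $(z,\ve)$ belong to a suitable nonempty Zariski open set, with $\ve$
nonresonant. Then the spectrum of $\Bc(z)$ on $V_w(\ve)[\nu]$ is simple.
Taking solutions identifies it with the set of points of $\Omega$ over
$f_{z,\nu}$ which are nondegenerate at all $1/z_i$. The fiber of
$\Omega\to\PP^N$ is reduced at these points.
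\end{lemma}

\begin{proof}
For nonresonant $\ve$ the module $V_w(\ve)$ is, up to a scalar twist, one
of the modules of \cite[Section~3]{fmo} for the rectangular pyramid with
$l$ columns. It is proved there that the $a_k(u)$ have a common eigenbasis
with pairwise distinct eigenvalues. By \eqref{limit}, the spectrum of
$\Bc(z)$ is simple for some $z$, and hence for all $(z,\ve)$ in a nonempty
open set.

Let $Y\subset\Omega$ be the subscheme on which, for each $i$, the
$(l-1+\nu_i)\times l$ matrix of the first Taylor coefficients of the
functions $x^{b_a}p_a$ at $1/z_i$ has rank less than $l$. At a point of $Y$
the Wronskian is divisible by $f_{z,\nu}$, and so is proportional to it.
Thus $Y$ is finite. By the Thom--Porteous formula
\cite[Theorem~14.4]{f}, the $i$-th condition represents the complete
symmetric polynomial of degree $\nu_i$ in the hyperplane classes of the
factors of $\Omega$. The number of points of $Y$, counted with their
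positive intersection multiplicities, is therefore the number of
nonnegative integer matrices with row sums $\nu_i$ and column sums $m_a$.
This is $\dim V_w(\ve)[\nu]$.

Near a point which is nondegenerate at all $1/z_i$, the scheme $Y$
coincides with the fiber over $f_{z,\nu}$. To see this, fix $i$ and choose
$l-1$ of the functions with independent jets of order $l-2$ at $1/z_i$.
Subtract a combination of them from the remaining function to obtain a
function $g$ vanishing to order at least $l-1$. The $i$-th condition says
that the next $\nu_i$ Taylor coefficients of $g$ vanish. Up to a unit, the
Wronskian is the result of applying to $g$ a monic operator of order $l-1$
with holomorphic coefficients. Its first $\nu_i$ Taylor coefficients are
thus related to these coefficients of $g$ by an invertible triangular
matrix.

By Lemmas~\ref{lem:poly}, \ref{lem:kernel} and $(*)$, the eigenvalues give
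$\dim V_w(\ve)[\nu]$ distinct nondegenerate points of $Y$. So there are no
other points, and all multiplicities equal $1$. At these points $Y$ is a
local complete intersection, and hence it is reduced.
\end{proof}

We now describe the possible limits of these operators as $\ve\to0$.
Denote by $\Op(z,\nu)$ the set of operators
\begin{equation}\label{opform}
D=\theta^l+q(x)^{-1}\big(r_1(x)\,\theta^{l-1}+\dots+r_l(x)\big),
\qquad \deg r_j\leqslant n,
\end{equation}
with polynomials $r_j$, such that:
\begin{itemize}
\item the values of $D$ at $x=0$ and $x=\infty$ are
$\prod_a(\theta-\be_a)$ and $\prod_a(\theta-\al_a)$, respectively;
\item all local solutions at the points $1/z_i$ are holomorphic;
\item the Wronskian is proportional to $x^{\be_1+\dots+\be_l}f_{z,\nu}(x)$.
\end{itemize}

\section{Construction of monodromy data}

Let $U=\bigoplus_cU_c$ be a space with a basis $e_1,\dots,e_l$, where $U_c$
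is spanned by the vectors of the block $c$. Put $G=\prod_c{\rm GL}(U_c)$.
By a flag we mean a collection of complete flags in the spaces $U_c$. Let
$O_w$ be the $G$-orbit of the pair of flags defined by the ordered bases
$(e_1,\dots,e_l)$ and $(e_{w^{-1}(1)},\dots,e_{w^{-1}(l)})$.

Let $\Xc$ be the variety of triples $(\xi,F,F')$, where $F$ and $F'$ are
flags preserved by $\xi\in{\rm Lie}\,G$. The eigenvalues of $\xi$, ordered
by $F$ and by $F'$, give maps $\ve,\ve':\Xc\to\CC^l$. Denote by $\Xc_w$ the
closure of the part of $\Xc$ lying over $O_w$. It is irreducible of
dimension $\dim G$. The locus $\ve=0$ in $\Xc$ is the Steinberg variety.
Its components $C_w$ are the closures of the conormal bundles of the
orbits $O_w$, and they have dimension $\dim G-l$.

For a complex number $k$ in the class $c$, let $F_k$ and $F'_k$ be the
members of $F$ and $F'$ in $U_c$ with
\[
\dim F_k=\#\{a\mid k-\be_a\in\ZZ_+\},\qquad
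\dim F'_k=\#\{a\mid \al_a-k\in\ZZ_+\},
\]
where $\ZZ_+$ is the set of nonnegative integers. Consider the finite sums
\begin{equation}\label{section}
v=\sum_k x^k\,v_k,\qquad v_k\in F_k\cap F'_k.
\end{equation}
The operator $\nabla=\theta+\xi$ preserves the space of such sums, and
\[
\det\big(v,\nabla v,\dots,\nabla^{l-1}v\big)=x^{\be_1+\dots+\be_l}f_v(x)
\]
for a polynomial $f_v$ of degree at most $N$. Let $\Yc$ be the variety of
quadruples $(\xi,F,F',v)$ with $f_v(0)\ne0$ and $\deg f_v=N$. For such a
quadruple, the coordinates of the function $x^{\xi}v$ are a basis of
solutions of a monic operator $D_v$ of order $l$. By Cramer's rule the
coefficients of $f_vD_v$ are polynomials of degree at most $N$.

\begin{lemma}\label{lem:bundle}
For a point of $\Yc$ the following hold.
\begin{itemize}
\item[(i)] The value of $D_v$ at $0$ is $\prod_a(\theta-\be_a-\ve_a)$. The
space $F_k$ is generated by $v_k,v_{k-1},\dots$ under the action of $\xi$.
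The flag $F$ is determined by $\xi$, $v$ and $\ve$. The analogous
statements hold at $\infty$, with $\al$, $F'$ and $\ve'$.
\item[(ii)] $F_k+F'_k=U_c$ for all $c$ and all $k$ in the class $c$.
\end{itemize}
Consequently, $\Yc$ is open in a vector bundle of rank $N+l$ over an open
subset of $\Xc$.
\end{lemma}

\begin{proof}
Let $\bar v$ be the sum of the images of the $v_k$ in
$\bigoplus_kF_k/F_{k-1}$, and let $\rho$ act on the $k$-th summand as
$k+\xi$. Up to a nonzero factor, $f_v(0)$ is the determinant of
$\bar v,\rho\bar v,\dots,\rho^{l-1}\bar v$. Thus
\begin{equation}\label{cyclic}
f_v(0)\ne0\quad\Longleftrightarrow\quad
\bar v\ \text{ is a cyclic vector for }\rho.
\end{equation}
In this case the value of $D_v$ at $0$ is the characteristic polynomial of
$\rho$, and the image of $v_k$ is a cyclic vector for $\xi$ in
$F_k/F_{k-1}$. An operator with a cyclic vector has only one invariant flag
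with a given ordering of the eigenvalues. This proves (i), the argument at
$\infty$ being the same.

The dimension of the space of sums \eqref{section} is $N+l$ plus the sum of
the codimensions of the spaces $F_k+F'_k$. So for (ii) it suffices to bound
this dimension by $N+l$. All sums $\sum x^kv_k$ with $v_k\in U_{k+\ZZ}$
form a free $\CC[x^{\pm1}]$-module of rank $l$. Its submodule generated by
$v,\dots,\nabla^{l-1}v$ has codimension $N$. Suppose that a sum of the form
\eqref{section} equals $\sum_jg_j\nabla^jv$ with Laurent polynomials $g_j$.
By Cramer's rule the $g_j$ are regular at $0$ and $\infty$, so they are
constants. The bound follows.
\end{proof}

If $f_v(x_0)\ne0$, then the values at $x_0$ of $v,\dots,\nabla^{l-1}v$ form
a basis of $U$. This gives, locally on $\Yc$, an equivariant map to the
space of bases. Hence the quotient $\Mc=\Yc/G$ exists as a complex space,
and $\Yc\to\Mc$ is a principal bundle. Let $\Mc_w$ and $\Mc_w^0$ be the
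parts of $\Mc$ lying over $\Xc_w$ and $C_w$. If nonempty, they are
irreducible of dimensions $N+l$ and $N$. We have the map
\[
\Phi=\big(f_v/f_v(0),\,\ve\big):\Mc\to\CC^N\times\CC^l,
\]
where $\CC^N$ is the space of polynomials of degree at most $N$ with
constant term $1$.

Over a small nonresonant $\ve$, a point of $\Xc_w$ is conjugate to the
triple formed by ${\rm diag}(\ve_1,\dots,\ve_l)$ and the two coordinate
flags defining $O_w$. The coordinates of $x^\xi v$ are then functions
$x^{b_a}p_a$ with $\deg p_a\leqslant m_a$. Therefore $\Mc_w$ is empty if
some $m_a<0$. Otherwise its fiber over such $\ve$ is an open subset of
$\Omega$, and $\Phi$ restricts to the Wronski map of
Lemma~\ref{lem:generic}.

\begin{lemma}\label{lem:rh}
A point of $\Mc$ with sufficiently small $\ve$ is determined by $D_v$,
$\ve$ and $\ve'$. Each $D\in\Op(z,\nu)$ equals $D_v$ for a unique point
$\mu(D)\in\Mc$ with $\ve=0$.
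\end{lemma}

\begin{proof}
The function $x^\xi v$ identifies $U$ with the dual of the space of
solutions of $D_v$. The monodromy around $0$ acts on $U_c$ by
$\exp2\pi i(c+\xi)$. For small $\ve$ it determines the spaces $U_c$ and the
operator $\xi$. Then $v$ is determined, and so are the flags, by
Lemma~\ref{lem:bundle}(i).

Now let $D\in\Op(z,\nu)$. Its solutions are holomorphic on the universal
cover of $\CC^*$. Identify the dual of the space of solutions with $U$, so
that the monodromy acts on $U_c$ by $\exp2\pi i(c+\xi)$ with nilpotent
$\xi$. Since $0$ and $\infty$ are regular singular points, evaluation of
solutions has the form $x^\xi v$ for a finite sum $v=\sum x^kv_k$ with
$v_k\in U_{k+\ZZ}$. Define $F_k$ as the space generated by
$v_k,v_{k-1},\dots$ under $\xi$. These spaces exhaust $U_c$, because the
coordinates of $x^\xi v$ are linearly independent. The vector $\bar v$ for
this filtration is cyclic for $\rho$. As in the proof of
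Lemma~\ref{lem:bundle}, the value of $D$ at $0$ is the characteristic
polynomial of $\rho$. Hence the $F_k$ have the required dimensions. Refine
them to the unique $\xi$-invariant flag $F$. Constructing $F'$ in the same
way from $v_k,v_{k+1},\dots$ we get a point of $\Yc$.
\end{proof}

We call the triple $(\xi,F,F')$ underlying $\mu(D)$ the
{\it monodromy datum\/} of $D$. It is a point of the Steinberg variety,
defined up to the action of $G$.

\begin{lemma}\label{lem:compact}
Let $\mu_t$ be a sequence in $\Mc_w$ with
$\Phi(\mu_t)=(f_{z_t,\nu},\ve_t)$, where $z_t\to z$ and $\ve_t\to0$.
Suppose that the corresponding operators $D_t$ have the form
\eqref{opform} for the twists $z_t$, and that their polynomials $r_j$
converge. Then the limit operator $D$ belongs to $\Op(z,\nu)$, and
$\mu_t\to\mu(D)$.
\end{lemma}

\begin{proof}
Fix a point $x_0\ne0$ with $q(x_0)\ne0$. Let $y_t$ be the $\CC^l$-valued
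fundamental solution of $D_t$ normalized at $x_0$. It is holomorphic on the
universal cover of $\CC^*$. By the continuous dependence of solutions on
the coefficients, $y_t$ converges locally uniformly away from the points
over $1/z_i$. By the maximum principle it also converges near these points.
So the solutions of $D$ are holomorphic there. The other conditions
defining $\Op(z,\nu)$ follow by continuity.

Write $y_t=\varphi_t\,x^{\xi_t}v_t$ with isomorphisms
$\varphi_t:U\to\CC^l$. The monodromy matrices of $y_t$ converge, and hence
so do their spectral subspaces $\varphi_t(U_c)$. After changing the
representatives of $\mu_t$ by elements of $G$, we may assume that
$\varphi_t$ converges to an isomorphism. Then $\xi_t$ and $v_t$ converge.
Along any subsequence on which the flags converge, the limit quadruple
satisfies \eqref{section}, and its polynomial $f_v$ is a nonzero multiple
of $f_{z,\nu}$. It is therefore a point of $\Yc$ with the operator $D$ and
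$\ve=0$. By Lemma~\ref{lem:rh} it represents $\mu(D)$. Since the flag
variety is compact, the whole sequence converges.
\end{proof}

Call $y\in W$ {\it admissible\/} if $\al_{y(a)}-\be_a\geqslant0$ for all
$a$, and
\begin{equation}\label{minimal}
\begin{aligned}
\be_a=\be_{a+1}\ &\Longrightarrow\ y(a)<y(a+1),\\
\al_a=\al_{a+1}\ &\Longrightarrow\ y^{-1}(a)<y^{-1}(a+1).
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:finite}
The fibers of $\Phi$ over the points $(f,0)$ are finite. The space
$\Mc^0_y$ is nonempty if and only if $y$ is admissible.
\end{lemma}

\begin{proof}
Let $\mu\in\Mc_w$ lie over $(f,0)$. The restriction of $\Phi$ to $\Mc_w$
has finite fibers over small nonresonant $\ve$, and these form a dense part
of $\Mc_w$. By comparing dimensions we see that $\mu$ is a limit of points
$\mu_t\in\Mc_w$ with generic images $(f_t,\ve_t)$. In particular, $f_t$ has
simple roots. Apply Lemma~\ref{lem:generic} to $\Y(\gl_N)$ and the weight
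$(1,\dots,1)$. It shows that the coefficients of $f_tD_t$ are the joint
eigenvalues of a fixed family of commuting matrices. By
Lemma~\ref{lem:poly} these matrices are polynomial in $\ve_t$ and the
inverse roots of $f_t$. The same is then true in the limit, whether or not
the roots of $f$ are distinct. This leaves finitely many possibilities for
$D_v$, and hence for $\mu$ by Lemma~\ref{lem:rh}.

For the second claim it suffices to consider a generic point of $C_y$. We
may take the coordinate flags and a generic $\xi$ sending each $e_{a'}$ to
a combination of those $e_a$ in its block for which $a<a'$ and
$y(a)<y(a')$. This operator has a cyclic vector on every quotient
$F_k/F_{k-1}$ and $F'_k/F'_{k+1}$ exactly when \eqref{minimal} holds. The
sum of all spaces $F_k\cap F'_k$ is $\xi$-invariant, and is spanned by the
$e_a$ with $\al_{y(a)}-\be_a\geqslant0$. So admissibility is necessary by
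Lemma~\ref{lem:bundle}(i). Conversely, if $y$ is admissible, then
$F_k\cap F'_k$ maps onto both quotients. A generic $v$ then gives a point
of $\Yc$, by \eqref{cyclic} and its analogue at $\infty$.
\end{proof}

Thus $f_v/f_v(0)$ defines a map $\Mc_y^0\to\CC^N$ with finite fibers
between spaces of equal dimension. For $D\in\Op(z,\nu)$ let $d_y(D)$ be its
local degree at $\mu(D)$, that is, the number of preimages near $\mu(D)$ of
a generic polynomial near $f_{z,\nu}$. We put $d_y(D)=0$ if
$\mu(D)\notin\Mc_y^0$. Hence
\begin{equation}\label{positive}
d_y(D)>0\quad\Longleftrightarrow\quad
\text{the monodromy datum of $D$ belongs to $C_y$}.
\end{equation}

Let $\Delta_w$ be the extension by zero of the constant perverse sheaf on
$O_w$, and let $\IC_w$ be the intersection cohomology complex of its
closure. Write their characteristic cycles as
\[
\Ch(\Delta_w)=\sum_ys_{yw}\,[C_y],\qquad \Ch(\IC_w)=\sum_ym_{yw}\,[C_y].
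\]
The $m_{yw}$ are nonnegative integers, with $m_{ww}=1$ and $m_{yw}=0$
unless $y\leqslant w$. They coincide with the corresponding numbers for the
Schubert variety labeled by $w$.

\begin{lemma}\label{lem:cc}
For $D\in\Op(z,\nu)$, the local degree of $\Phi|_{\Mc_w}$ at $\mu(D)$
equals $\sum_ys_{yw}\,d_y(D)$. Here the degree is zero if
$\mu(D)\notin\Mc_w$.
\end{lemma}

\begin{proof}
We use the known fact that $\Ch(\Delta_w)$ is the intersection cycle of
$\Xc_w$ with the equations $\ve_1=\dots=\ve_l=0$; see \cite{g, kt} and
\cite[Section~3.4]{cg}. Let us recall the reason. The boundary of $O_w$ in
its closure is the zero set of a $G$-invariant section $s$ of a line
bundle, namely an extremal Pl\"ucker coordinate of a regular weight
$\lambda$. By Ginzburg's formula \cite[Theorem~3.2]{g}, the characteristic
cycle is the limit as $t\to0$ of the conormal bundle of $O_w$ shifted by
$t\,d\log s$. In local trivializations of the twisted cotangent bundle,
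this shifted variety is the fiber of $\Xc_w$ over $t\lambda$.

The maps $\Yc\to\Xc$ and $\Yc\to\Mc$ are smooth, the first one by
Lemma~\ref{lem:bundle}. Hence the same equations cut out on $\Mc_w$ the
cycle $\sum_ys_{yw}[\Mc_y^0]$. By Lemma~\ref{lem:finite} the components of
$\Phi-\Phi(\mu(D))$ form a system of parameters at $\mu(D)$, and its
multiplicity is the local degree. It remains to apply the associativity
formula for multiplicities \cite[Example~7.1.8]{f}, intersecting first with
$\ve=0$ and then with the $N$ remaining equations.
\end{proof}

\section{Description of the spectrum}

We can now state the main result.

\begin{thm}\label{thm:main}
Let $z_1,\dots,z_n$ be distinct nonzero complex numbers and let $\nu$ be
any weight. The eigenvalues of $\Bc(z)$ on $L_w[\nu]$ are exactly those
operators $D\in\Op(z,\nu)$ whose monodromy datum belongs to the
characteristic variety of $\IC_w$. The multiplicity of $D$ equals
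\begin{equation}\label{mult}
\sum_{y\leqslant w}m_{yw}\,d_y(D).
\end{equation}
\end{thm}

\begin{proof}
Consider first a nonzero module $V_w$. Choose a sequence
$(z_t,\ve_t)\to(z,0)$ of points as in Lemma~\ref{lem:generic}. The joint
spectrum of commuting matrices, counted with multiplicities, depends
continuously on the matrices. So the multiplicity of an eigenvalue $D$ on
$V_w[\nu]$ is the number of eigenvalues on $V_w(\ve_t)[\nu]$ which are
close to $D$ for large $t$. By Lemma~\ref{lem:generic} these eigenvalues
are points of $\Mc_w$ over $(f_{z_t,\nu},\ve_t)$.
Lemma~\ref{lem:compact} shows that $D\in\Op(z,\nu)$ and that these points
tend to $\mu(D)$.

Conversely, take any $D\in\Op(z,\nu)$. Its space of solutions is
nondegenerate at the points $1/z_i$ by $(*)$, and nondegeneracy is an open
condition. Therefore, for large $t$, every point of $\Mc_w$ near $\mu(D)$
over $(f_{z_t,\nu},\ve_t)$ is an eigenvalue by Lemma~\ref{lem:generic}, and
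$\Phi|_{\Mc_w}$ has local degree $1$ at it. By conservation of number,
there are as many such points as the local degree at $\mu(D)$. Together
with Lemma~\ref{lem:cc}, this proves that the multiplicity of $D$ on
$V_w[\nu]$ is
\begin{equation}\label{standard}
\sum_ys_{yw}\,d_y(D).
\end{equation}
This also holds if $V_w=0$, since $\Mc_w$ is then empty.

Multiplicities of eigenvalues are additive on the Grothendieck group, and
the normalization of the $\si_k(u)$ is the same for all modules $V_y$. In
the Grothendieck group of perverse sheaves we have
\[
[\IC_w]=\sum_{y\leqslant w}(-1)^{\ell(w)-\ell(y)}P_{yw}(1)\,[\Delta_y],
\]
with the same coefficients as in \eqref{kl}. Taking characteristic cycles
and using \eqref{standard} we obtain \eqref{mult}. All terms of
\eqref{mult} are nonnegative, so the first assertion follows from
\eqref{positive}.
\end{proof}

If the closure of $O_w$ is smooth, then the characteristic variety is the
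single component $C_w$. In particular, for the longest element $w$ the
condition of the theorem is $\xi=0$, that is, the solutions of $D$ contain
no logarithms.

As an illustration, take $\be=(0,1)$ and $\al=(2,1)$. The identity
permutation gives the symmetric square of $\CC^n$, and the transposition
gives the exterior square. Their eigenvalues for generic $z$ are the
operators with the respective spaces of solutions
\[
\langle\,1+c\,x\log x+a\,x^2,\ x\,\rangle
\qquad\text{and}\qquad
\langle\,1+b\,x,\ x+a\,x^2\,\rangle.
\]
The constants are found by equating $f_{z,\nu}$ to $1-cx-ax^2$ and to
$1+2ax+abx^2$, respectively. If $f_{z,\nu}$ has a double root, then the
second space is degenerate at it and gives no element of $\Op(z,\nu)$. This
reflects the absence of the weight $(2,0,\dots,0)$ from the exterior
square.

For weights without repetitions the local degrees can be eliminated. Denote
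by $\Op_y(z,\nu)$ the subset of $\Op(z,\nu)$ consisting of the operators
with monodromy datum in $C_y$.

\begin{thm}\label{thm:simple}
Suppose that all $\nu_i\in\{0,1\}$ and that $z$ is generic.
\begin{itemize}
\item[(i)] The set $\Op(z,\nu)$ is the disjoint union of the nonempty sets
$\Op_y(z,\nu)$, where $y$ runs over the admissible elements of $W$. Each of
them is one orbit of the monodromy obtained by varying the polynomial
$f_{z,\nu}$.
\item[(ii)] Every element of $\Op_y(z,\nu)$ has multiplicity $m_{yw}$ in
$L_w[\nu]$.
\item[(iii)] The spectrum of $\Bc(z)$ on $L_w[\nu]$ is simple if and only
if $m_{yw}\leqslant1$ for all admissible $y$. If this condition fails, then
the spectrum is not simple for any $z$.
\end{itemize}
\end{thm}

\begin{proof}
The polynomial $f=f_{z,\nu}$ is now a generic point of $\CC^N$. Its roots
are simple, so the coefficients of $D_v$ have at most simple poles at every
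point of $\Mc$ over $(f,0)$. Hence $D\mapsto\mu(D)$ is a bijection of
$\Op(z,\nu)$ with this fiber.

Let $y$ be admissible. By Lemmas~\ref{lem:rh} and \ref{lem:finite}, the
pairs $(f,D_v)$ arising from $\Mc_y^0$ form an irreducible constructible
set of dimension $N$, which is in bijection with $\Mc_y^0$ and has finite
fibers over $\CC^N$. Over a Zariski open subset of $\CC^N$ it is therefore
a connected unramified covering. Two distinct spaces $\Mc_y^0$ intersect in
dimension less than $N$, so they have no common points over a generic $f$.
This proves (i), and shows that $d_y(D)=1$ and $d_{y'}(D)=0$ for
$D\in\Op_y(z,\nu)$ and $y'\ne y$. Now (ii) and the first part of (iii)
follow from Theorem~\ref{thm:main}. The second part holds because
simplicity of the spectrum is an open condition on $z$.
\end{proof}

Take $n=N$, let the $\be_a$ be distinct integers, and let the $\al_a$ be
distinct integers exceeding all of them. Then every $y$ is admissible, and
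the entire characteristic cycle of any Schubert variety of type $A$ can be
read off from the spectrum of a spin chain. Kashiwara and Saito~\cite{ks}
and Williamson~\cite{w} found Schubert varieties with reducible
characteristic variety. By Theorem~\ref{thm:simple} they give irreducible
$\Y(\gl_n)$-modules in which the eigenvalues on a single weight space form
more than one monodromy orbit. In contrast, for Schubert varieties pulled
back from a Grassmannian the characteristic cycle is $[C_w]$ by \cite{bfl}.
For them the spectrum on $L_w[(1,\dots,1)]$ is generically simple and forms
one orbit.

Finally, we return to the Gelfand--Tsetlin subalgebra. A {\it pattern\/} of
$L_w$ is a joint eigenvalue of the polynomials $\si_0(u)\,a_k(u)$,
$k=1,\dots,n$. Let ${\rm ch}\,L_w$ be the formal sum of the patterns with
their multiplicities. To an operator \eqref{oper} we attach the tuple of
polynomials $\si_k(u)/(z_1\dots z_k)$, and we understand limits of
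operators in terms of these tuples.

\begin{cor}\label{cor:gt}
Let $z$ vary so that all ratios $z_{i+1}/z_i$ tend to zero. For each
$y\in W$ the formal sum
\[
\sum_\nu\sum_{D\in\Op(z,\nu)}d_y(D)\,[D]
\]
has a limit $\chi_y$ with nonnegative coefficients, and
\[
{\rm ch}\,L_w=\sum_{y\leqslant w}m_{yw}\,\chi_y.
\]
In particular, the patterns of $L_w$ are exactly the limits of the
operators whose monodromy data lie in the characteristic variety of
$\IC_w$.
\end{cor}

\begin{proof}
By \eqref{limit} the spectrum of $L_w$, with multiplicities, tends to
${\rm ch}\,L_w$. The matrix $(m_{yw})$ is unitriangular. Hence, by
Theorem~\ref{thm:main}, the displayed sum is an integer combination of the
spectra of the modules $L_w$, with coefficients independent of $z$. So it
has a limit. Its points are among the eigenvalues on $L_y$, and therefore
stay bounded, while its coefficients are nonnegative. The limit thus has
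nonnegative coefficients. The formula for ${\rm ch}\,L_w$ is the limit of
\eqref{mult}.
\end{proof}

Positive expansions of irreducible characters in terms of
Mirkovi\'c--Vilonen cycles were studied in \cite{kllpw}, and characteristic
cycles of Schubert varieties were related to the Mirkovi\'c--Vilonen basis
in \cite{mv}. It is natural to expect that the $\chi_y$ are the characters
attached to that basis, but we do not prove this.

\end{document}
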